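\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\pd}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\ple}{\preccurlyeq}
\newcommand{\n}[1]{\|#1\|}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\jb}[1]{\langle#1\rangle}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\bp}{\mathbf p}
\newcommand{\bw}{\mathbf w}
\newcommand{\bF}{\mathbf F}
\newcommand{\bB}{\mathbf B}
\newcommand{\bN}{\mathbf N}
\newcommand{\be}{\mathbf e}
\newcommand{\fo}{\mathfrak o}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Relaxation to the Ground States in the Energy Space for the Cubic Schr\"odinger Equation with the Coulomb Potential}
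\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper concerns small finite energy solutions of the cubic Schr\"odinger equation with the potential of the hydrogen atom. Such a solution is the sum of a nonlinear ground state and a remainder. We prove that if the ground state keeps a definite share of the solution, then the remainder tends to zero on every bounded set. The data need be neither symmetric nor localized, and we make no spectral or nondegeneracy hypothesis.

The obstacle to a result of this kind is the discrete spectrum. In the linearized equation an excited state oscillates forever. It can decay only because the nonlinearity couples it to the continuous spectrum, a mechanism known as the nonlinear Fermi golden rule \cite{Si}. The earlier work falls into three groups.

1. \emph{One eigenvalue.} Asymptotic stability of small solitary waves was proved for localized data in \cite{SW1,PW}. Gustafson, Nakanishi and Tsai \cite{GNT} proved it, together with asymptotic completeness, in the energy space. One of their stated motives was the problem with many eigenvalues.

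2. \emph{Finitely many eigenvalues.} See \cite{BP,TY,SW2}, and \cite{GW} for degenerate ones. Cuccagna and Maeda \cite{CM1} extended \cite{GNT} to any finite number of simple eigenvalues. In these works the potential is short range or absent, and the nonvanishing of the golden rule coefficients is a hypothesis. The survey \cite{CM2} describes this theory.

3. \emph{Attractive Coulomb potentials.} Here there are infinitely many eigenvalues. Well-posedness and orbital stability are known \cite{CL,MZZ,Di}, and linear dispersive estimates have been obtained recently \cite{GJZ}. For the Hartree atom, Lenzmann and Lewin \cite{LL} bounded the time averages of the local mass, and conjectured that every weak limit of a solution is a stationary state. We know of no published proof of such a convergence near a ground state, for the Hartree or the cubic nonlinearity.

We study
\begin{equation}\label{NLS}
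i\pd_t\psi=H\psi+\sigma|\psi|^2\psi,\qquad H=-\Delta-\frac2{|x|},\qquad \psi(0)=\psi_0\in H^1(\R^3),
\end{equation}
with either sign $\sigma=\pm1$. Any positive nuclear charge can be scaled to this one. The eigenvalues of $H$ are $-1/n^2$, with multiplicity $n^2$, and the ground state is $\phi_0=\pi^{-1/2}e^{-r}$, where $r=|x|$. The mass $\n\psi_2^2$ and the energy $\mathcal E(\psi)=(\psi,H\psi)+\frac\sigma2\n\psi_4^4$ are conserved. Hence small data give global solutions with $\n{\psi(t)}_{H^1}\les\n{\psi_0}_{H^1}$.

For small $z=z_1+iz_2$ there is a nonlinear ground state $Q[z]\approx z\phi_0$, which solves $HQ+\sigma|Q|^2Q=EQ$ with $E=E[z]=-1+O(|z|^2)$. As in \cite{GNT}, we write
\begin{equation}\label{dec}
\psi(t)=Q[z(t)]+\eta(t),\qquad \Im(\eta,\pd_{z_j}Q[z])=0\quad(j=1,2).
\end{equation}

\begin{theorem}[Relaxation to the ground states]\label{thm1}
For each $\kappa>0$ there is $\e_0>0$ with the following property. If $\n{\psi_0}_{H^1}\le\e\le\e_0$ and $\liminf_{t\to\infty}|(\phi_0,\psi(t))|\ge\kappa\e$, then as $t\to\infty$
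\[
\n{\psi(t)-Q[z(t)]}_{L^2(B)}\to0\quad\text{for every ball }B,\qquad \dot z+iE[z]z\to0 .
\]
In particular every weak limit of $\psi(t)$ in $H^1$ is a nonlinear ground state.
\end{theorem}

The hypothesis can be checked on the data.

\begin{corollary}[Below the first excited level]\label{cor}
These conclusions hold whenever $\mathcal E(\psi_0)\le-(\frac14+\kappa)\n{\psi_0}_2^2$ and $\n{\psi_0}_{H^1}$ is small in terms of $\kappa>0$. Thus they hold in a full $H^1$ neighborhood of each small $Q[z]\ne0$.
\end{corollary}

Indeed, negative energy gives $\n{\psi_0}_{H^1}\les\n{\psi_0}_2$, and $(\psi,H\psi)\ge-\frac14\n\psi_2^2-\frac34|(\phi_0,\psi)|^2$.

The corollary is the local asymptotic stability of the family of ground states. It is the statement conjectured in \cite{LL}, for the cubic equation and this range of data. The conclusion is weaker than the one in \cite{GNT} in two respects: we do not prove that $|z(t)|$ has a limit, and we do not describe $\eta$ far from the nucleus.

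Theorem \ref{thm1} follows from a Liouville theorem. For dyadic $\rho\ge2$ let $\Omega_\rho=\{\rho\le r<2\rho\}$, and let $\Omega_1=\{r<2\}$. Set
\[
\n f_{L^pL^q[\rho]}=\sup_{|I|=\rho^{3/2}}\n f_{L^p(I;L^q(\Omega_\rho))}.
\]
The length $\rho^{3/2}$ of the time interval $I$ is the Kepler period at radius $\rho$. We call a solution $v\in C(\R;H^1)$ \emph{nonradiating of size $\e$} if
\begin{equation}\label{nr}
\n v_{L^\infty H^1}\le\e,\qquad \n{\nabla v}_{L^2L^2[\rho]}\le\e\rho^{1/4}\quad\text{for all }\rho .
\end{equation}

\begin{theorem}[Rigidity]\label{thm2}
Let $\e$ be small in terms of $\kappa>0$. If $v$ is nonradiating of size $\e$ and $|(\phi_0,v(t))|\ge\kappa\e$ for all $t$, then $v=e^{-iE[z]t}Q[z]$ for a constant $z$.
\end{theorem}

Small solutions with precompact orbit are nonradiating, so there are no breathers or other almost periodic solutions near a small ground state. The reduction to a Liouville theorem follows \cite{MM,Ta}, and the use of the time spectrum of limit solutions follows \cite{KK}.

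\medskip\noindent{\bf Remarks.}
If $\eta$ oscillates at an excited level, then $\bar Q\eta^2$ has frequency in $[\frac12,1]$ and should radiate. The difficulty comes from states of large angular momentum $\ell$. They live at distance at least $\ell^2/2$, and their size near the nucleus is about $\ell^{-\ell}$. So their radiation is far smaller than their own nonlinear interactions, and no golden rule inequality with a uniform constant is available.

We therefore measure everything by the size $M$ of $\eta$ near the nucleus. Sections 3 and 4 show that distant states produce frequencies of order one only at size $O(M^\infty)$, and that $\eta$ has size $M^{1-o(1)}$ up to distances much larger than $\log(1/M)$. Section 5 shows that every superposition of excited states radiates. Two facts are used there. First, for $\eta\approx(x_1+ix_2)^\ell$ the function $\phi_0\eta^2$ peaks at $r=2\ell$, where its wave number is exactly the resonant one. Second, the top degree part of a product of spherical harmonics is a pointwise product of functions on $SO(3)$, and $\n{h^2}_{L^1}=\n h_{L^2}^2$. The Appendix proves that the golden rule coefficients we need are all positive.

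\section{Preliminaries}

We write $D=i\pd_t$, and the \emph{spectrum} of a function refers to $D$. Fix an even cutoff $\chi_0$ supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Put $f_{<\tau}=\chi_0(D/\tau)f$, $f_{\ge\tau}=f-f_{<\tau}$ and, for dyadic $\tau$, $f_\tau=f_{\ge\tau}-f_{\ge2\tau}$. These operators are bounded in all the norms $L^pL^q[\rho]$. Note that
\begin{equation}\label{para}
(|f|^2f)_{\ge\tau}=\big(|f|^2f-|f_{<\tau/8}|^2f_{<\tau/8}\big)_{\ge\tau}.
\end{equation}
Fix also $\theta(t)\asymp\jb t^{-100}$ with spectrum in $[-\frac1{10},\frac1{10}]$ and $|\theta'|\les\theta$. We write $\theta_T$ for any translate of $\theta(t/T)$. The projection onto spherical harmonics of degree $\ell$ is $\Pi_\ell$.

\begin{lemma}[Ground states]\label{gs}
Fix $\frac12<b<1$. For small $z$, the map $z\mapsto Q[z]=z(\phi_0+O(|z|^2))$ is smooth into $e^{-br}H^2$. Each $Q[z]$ is radial, and real if $z$ is real. In \eqref{dec}, $z=(\phi_0,\psi)+O(\n\psi_2^3)$ is a smooth function of $e^{-r/2}\psi\in L^2$, and
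\begin{equation}\label{mod}
\begin{gathered}
(D-H)\eta=\sigma(|\psi|^2\psi-|Q|^2Q)-i\,dQ[z](\dot z+iEz),\\
|\dot z+iEz|\les\int e^{-br}(|Q|+|\eta|)|\eta|^2dx .
\end{gathered}
\end{equation}
\end{lemma}

This is contained in Lemmas 2.1 and 2.3 and Section 3.2 of \cite{GNT}; the parts we quote use only that $-1$ is a simple isolated eigenvalue. Smoothness and the weight are obtained by applying the implicit function theorem in $e^{-br}H^2$.

Define $e^\tau_\rho(w)=\rho^{-1/2}\big(\tau^{1/4}\n w_{L^2L^2[\rho]}+\tau^{-1/4}\n{\nabla w}_{L^2L^2[\rho]}\big)$.

\begin{lemma}[Strichartz estimate]\label{str}
If $\tau\rho\ge1$ and $(D-H)w=F$, then
\[
\n w_{L^\infty L^2[\rho]}+\n w_{L^2L^6[\rho]}\les\sum_{\rho/2\le\rho'\le2\rho}\Big(e^\tau_{\rho'}(w)+\n F_{(L^1L^2+L^2L^{6/5})[\rho']}\Big).
\]
\end{lemma}
\begin{proof}
Let $\rho$ be large. On $r\ge\rho/2$ the potential agrees with a smooth $V$ such that $|\pd^\alpha V|\les\rho^{-1-|\alpha|}$. After the scaling $(t,x)=(\rho^{3/2}t',\rho^{3/4}x')$, its derivatives of order at least two are bounded uniformly in $\rho$. For such potentials the propagator is $O(|t'|^{-3/2})$ from $L^1$ to $L^\infty$ on a fixed time interval \cite{Fu}. So the endpoint Strichartz estimates \cite{KT} hold for times $\rho^{3/2}$. For bounded $\rho$ they hold because $1/r$ is a bounded function plus a small $L^{3/2}$ function. Apply them to a smooth truncation of $w$ near $\Omega_\rho$, on subintervals of length $\rho/\sqrt\tau$, and average over the initial time. The square sum of the data and commutator terms is bounded by the $e^\tau_{\rho'}(w)$.
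\end{proof}

Our weighted estimates come from the radial energy identity of \cite{CV,Da}. Put $W=re^{\varphi(r)}f$ and $G=re^{\varphi(r)}(D-H)f$, regarded as functions of $r$ with values in $L^2(\R\times S^2)$. Then
\begin{equation}\label{Weq}
G=W''-2\varphi'W'+(D+r^{-2}\Delta_{S^2}+U)W,\qquad U=2/r+\varphi'^2-\varphi''.
\end{equation}
Pairing with $2a(r)W'$, where $a(0)=0$, gives
\begin{multline}\label{id}
\int_0^\infty(a'+4a\varphi')\n{W'}^2+a'(DW,W)+\Big(\frac{2a}r-a'\Big)\frac{\n{\nabla_{S^2}W}^2}{r^2}+(aU)'\n W^2\,dr\\
=-2\Re\int_0^\infty a\,(G,W')\,dr .
\end{multline}
With $a=r^2$ and $\varphi=\vartheta r$, $\vartheta\ge0$, we obtain, for $f$ compactly supported in $x$ with spectrum in $[-\vartheta^2,\infty)$,
\begin{equation}\label{rel}
\n{e^{\vartheta r}f}_{L^2L^2}\le\n{r^{3/2}e^{\vartheta r}(D-H)f}_{L^2L^2}.
\end{equation}

Let $g_{\ell,\tau}$ be the entire solution of $g''+\frac{2\ell+2}rg'+(\tau+\frac2r)g=0$ with $g(0)=1$. If $h$ is a homogeneous harmonic polynomial of degree $\ell$, then $(H-\tau)(g_{\ell,\tau}h)=0$. Majorizing the power series gives
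\begin{equation}\label{gb}
|g_{\ell,\tau}(r)|\le\exp\big(|\tau|^{1/2}|r|+3|r|^{1/2}\big)\qquad(\Re\ell\ge0;\ r,\tau\in\mathbb C).
\end{equation}
Kummer's integral \cite[13.4.1]{DLMF} reads
\begin{equation}\label{kum}
g_{d,k^2}(r)=C_{d,k}\int_{-1}^1e^{ikr\zeta}(1+\zeta)^{d+i/k}(1-\zeta)^{d-i/k}d\zeta ,
\end{equation}
where $|C_{d,k}|\asymp\jb d^{1/2}$ in the ranges we use. The path may be moved to the upper unit semicircle, on which $|1-\zeta^2|=2\Im\zeta$. The two paths give, for $\tau=k^2\in[\frac14,\frac32]$, $r>0$ and $j\le2$,
\begin{equation}\label{tb}
r^d|\pd_\tau^jg_{d,\tau}(r)|\les\jb r^2\jb d^C\min\big(r^d,(2/k)^dd!\big).
\end{equation}

The next two lemmas are proved in the Appendix.

\begin{lemma}[Golden rule coefficients]\label{pos}
Let $\ell\ge0$, and let $\tau=0$ or $\tau=-1/n^2$ with $n>\max(\ell,1)$. Then
\[
\int_0^\infty e^{-r}g_{\ell,\tau}^2\,g_{2\ell,1+2\tau}\,r^{4\ell+2}dr>0.
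\]
\end{lemma}

Let $k_0=\sqrt{-E}$, and let $Q_\infty=e^{-k_0r}\mathrm U(1-1/k_0,2,2k_0r)$, where $\mathrm U$ is Tricomi's function. This is the decaying radial solution of $(H-E)Q_\infty=0$ in $r>0$. By variation of constants from infinity,
\begin{equation}\label{Qinf}
z^{-1}Q[z]=c_*Q_\infty+O(|z|^2e^{-2r}/r),\qquad c_*\to\pi^{-1/2}\quad(z\to0).
\end{equation}
For $d=\ell+\ell'-2j$ put
\[
B=\int_0^\infty Q_\infty\,g_{\ell,\tau}\,g_{\ell',\tau'}\,g_{d,\tau+\tau'-E}\,r^{2d+2j+2}dr .
\]
Let $B_*(d,\tau+\tau')$ be the value of $B$ with the same $d$ and $\tau+\tau'$, but with $j=0$, $\ell=\ell'$ and $\tau=\tau'$.

\begin{lemma}[Large degrees]\label{sad}
There is $\de_0>0$ such that the following holds as $\ell_0\to\infty$, $E\to-1$ and $\mu\to0$. On the complex domain $|\ell-\ell_0|,|\ell'-\ell_0|,|j|\le2\de_0\ell_0$, $|\tau|,|\tau'|\le\mu$, the functions $B$ and $B_*$ are holomorphic and nonzero, and
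\[
\log\frac B{B_*}=2j\log\ell_0+O\big(|j|+|\ell-\ell'||\tau-\tau'|+\ell_0|\tau-\tau'|^2\big)+o\big(|\ell-\ell'|^2/\ell_0\big).
\]
For integers $d=2\ell_0+o(\ell_0)$ we have $|B_*|=e^{o(\ell_0)}2^d(d!)^2$.
\end{lemma}

\section{Nonradiating solutions}

We first reduce Theorem \ref{thm1} to Theorem \ref{thm2}. Then we prove a linear estimate, and use it to show that nonradiating solutions are smooth in time.

\subsection{Limits of solutions}

Fix $\rho$, and let $\rho_s(t)=(\rho^{3/2}+|t-s|)^{2/3}$. Put $a=y^5/\jb y^5$ with $y=r/\rho_s(t)$, and $\mathcal M_s(t)=\Im\int a\bar\psi\,\pd_r\psi\,dx$. With $\tilde a=a_r+2a/r$ and the angular gradient $\nabla_\perp$, the Morawetz identity is
\[
\mathcal M_s'=\int2a_r|\pd_r\psi|^2+\frac{2a}r|\nabla_\perp\psi|^2-\Big(\frac{\Delta\tilde a}2+\frac{2a}{r^2}\Big)|\psi|^2+\frac\sigma2\tilde a|\psi|^4+a_t\Im(\bar\psi\,\pd_r\psi)\,dx .
\]
We have $\tilde a\les a/r$ and $|\Delta\tilde a|+a/r^2+a_t^2/a_r\les\rho_s^{-2}$. The trace inequality and the two dimensional Gagliardo--Nirenberg inequality give
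\[
\int_{|x|=r}|\psi|^4\les\e^2\int_{|x|=r}\big(|\nabla_\perp\psi|^2+r^{-2}|\psi|^2\big).
\]
Therefore
\[
\mathcal M_s'\ge c\int a_r|\nabla\psi|^2dx-C\e^2\rho_s^{-2},\qquad\int_\R\rho_s^{-2}dt\les\rho^{-1/2}.
\]
In particular the bounded function $\mathcal M_0$ has a limit at $+\infty$. Now $\mathcal M_s(s/2)=\mathcal M_0(s/2)$, and $\mathcal M_s(\infty)=\mathcal M_0(\infty)$ because $\rho_s/\rho_0\to1$ as $t\to\infty$. Integrating over $[s/2,\infty)$, we get
\[
\limsup_{s\to\infty}\int_{|t-s|\le\rho^{3/2}}\int_{\Omega_\rho}|\nabla\psi|^2\les\e^2\rho^{1/2}.
\]
For a precompact orbit $\mathcal M_s(\pm\infty)=0$, and this bound holds for every $s$.

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $t_n\to\infty$. A subsequence of $\psi(t_n+\cdot)$ converges weakly in $H^1$, locally uniformly in time, to a solution $v$. By uniqueness \cite{Ca}, $v\in C(\R;H^1)$. We have just shown that $v$ is nonradiating of size $C\e$, so $v(0)=Q[z]$ by Theorem \ref{thm2}. By Lemma \ref{gs}, $z(t_n)\to z$ and $\eta(t_n)\rightharpoonup0$ in $H^1$. Rellich's theorem and \eqref{mod} finish the proof.
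\end{proof}

\subsection{A linear estimate}

Let $w\in L^\infty H^1$ have spectrum in $\tau/2\le|\cdot|\le2\tau$, with $F=(D-H)w\in L^\infty L^2$. Put
\begin{gather*}
N_\rho=\n F_{L^1L^2[\rho]},\qquad S_\rho=e^\tau_\rho(w)+\n w_{L^\infty L^2[\rho]}+\n w_{L^2L^6[\rho]}+N_\rho,\\
\bar S_\rho=\sup_{\rho'\ge\rho}(\rho'/\rho)^{1/4}S_{\rho'}.
\end{gather*}
Radii smaller than $1$ are read as $1$.

\begin{lemma}\label{lin}
There are $c,C_0>0$ such that, for $\tau\rho\ge C_0$,
\[
S_\rho^2\les\sum_{\rho'\ge\rho/16}N_{\rho'}\bar S_{\rho'/2}+e^{-c\sqrt\tau\rho}\bar S_{\rho/16}^2+(\tau\rho)^{-1/4}\bar S_\rho^2 .
\]
\end{lemma}
\begin{proof}
By Lemma \ref{str} it suffices to bound $e^\tau_{\rho'}(w)^2$ for $\rho/2\le\rho'\le2\rho$. We may assume that the spectrum has one sign. Caccioppoli's inequality at fixed time, and Bernstein's inequality in time for $Dw$ and $F$, give
\begin{equation}\label{cac}
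\n{\,|\nabla w|+(\sqrt\tau+1/r)|w|\,}_{L^\infty L^2[\rho']}\les\sqrt\tau\,\bar S_{\rho'/2}\qquad(\rho'\ge\rho/16).
\end{equation}
If $\rho\ge32$, let $\chi(r)$ rise from $0$ to $1$ on $[\rho/16,\rho/8]$. Let $\varphi=-c\sqrt\tau\rho\,\Phi(r/\rho)$, where $\Phi$ falls from $1$ to $0$ on $[\frac18,\frac14]$. If $\rho\le16$, take $\chi=1$ and $\varphi=0$. Let $f=\theta_T\chi w$ with $T=\rho^{3/2}$, and $a=r/(\rho+r)$. Then $2a/r-a'\ge a'$, and $|(aU)'|\ll\tau a'$ if $c$ is small and $C_0$ is large. For positive spectrum, \eqref{id} gives
\[
Y:=\int a'\big(\n{W'}^2+r^{-2}\n{\nabla_{S^2}W}^2+\tau\n W^2\big)dr\les\int\big(|G|,|W'|+\sqrt\tau|W|\big)dr .
\]
For negative spectrum the same bound follows on pairing \eqref{Weq} with $a'W$, using Hardy's inequality if $\rho\le16$. The supremum of $Y$ over the translates of $\theta_T$ controls $\sqrt\tau\,e^\tau_{\rho'}(w)^2$.

There are three terms in $G$. By \eqref{cac}, $F$ contributes $\sqrt\tau\sum N_{\rho'}\bar S_{\rho'/2}$. The commutator $[\Delta,\chi]w$ contributes $\sqrt\tau e^{-2c\sqrt\tau\rho}\bar S_{\rho/16}^2$. The term with $\theta_T'$ contributes $(\tau\rho)^{-1/2}Y$ on $r\le4\rho$, which is absorbed. On $\Omega_{\rho'}$ with $\rho'\ge4\rho$ we estimate it either by \eqref{cac} or by $e^\tau_{\rho'}$. This gives
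\[
\sqrt\tau\sum_{\rho'\ge4\rho}\min\big(1,(\tau\rho)^{-1/2}\rho'/\rho\big)\bar S_{\rho'/2}^2\les\sqrt\tau(\tau\rho)^{-1/4}\bar S_\rho^2 .\qedhere
\]
\end{proof}

\subsection{Regularity}

\begin{lemma}\label{reg}
Let $v$ be nonradiating of small size $\e$. Then $\n v_{L^2L^6[\rho]}\les\e$ and $|v|\les\e\jb r^{-1/4}$. For any $s$ and $j$, if $\e$ is small in terms of them,
\[
S_\rho(v_\tau)\les_s\e(\tau\rho)^{-s}\quad(\tau\rho\ge1),\qquad\n{\pd_t^jv}_{L^\infty H^2}\les_j\e .
\]
\end{lemma}
\begin{proof}
Write $|w|_\rho=\n w_{L^2L^6[\rho]}$. Sums over $\rho'$ run over $\rho/2\le\rho'\le2\rho$. Since $\n v_{L^\infty L^3}\les\e$, Lemma \ref{str} with $\tau=1/\rho$ and \eqref{nr} give $|v|_\rho\les\e+\e^2\sum|v|_{\rho'}$. As $|v|_\rho$ grows at most polynomially in $\rho$, iteration gives $|v|_\rho\les\e$. Interpolating with $L^\infty L^6$, we get $\n v_{L^4L^6[\rho]}\les\e$. So by \eqref{para},
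\begin{equation}\label{Nv}
N_\rho(v_\tau)\les\e^2|v_{\ge\tau/8}|_\rho .
\end{equation}

Let $f=\theta_T\chi v_{\ge\tau}$, where $T=\rho^{3/2}$ and $\chi$ is a cutoff adapted to $\Omega_\rho$. Pair the equation for $f$ with $\operatorname{sgn}(D)f$. By \eqref{nr} and Sobolev's inequality, $\tau\n f_{L^2L^2}^2\les\e^2\rho^{1/2}$. Thus $e^\tau_\rho(v_{\ge\tau})\les\e(\tau\rho)^{-1/4}$, and Lemma \ref{str} gives
\[
|v_{\ge\tau}|_\rho\les\e(\tau\rho)^{-1/4}+\e^2\sum|v_{\ge\tau/8}|_{\rho'} .
\]
Iterating, and using \eqref{Nv} and Lemma \ref{str} again, we obtain the claim for $s=\frac14$.

For larger $s$ put $\omega(x)=\min(x^s,Kx^{1/4})$ and $b=\sup_{\tau\rho\ge1}\omega(\tau\rho)S_\rho(v_\tau)<\infty$. If $\tau\rho$ exceeds a large constant depending on $s$, then Lemma \ref{lin} and \eqref{Nv} give $\omega(\tau\rho)S_\rho(v_\tau)\le b/2$. Hence $b\les_s\e$, and we let $K\to\infty$.

Summing over $\tau$ and $\rho$, and using \eqref{cac} and the equation, we bound $\pd_t^jv$ in $H^2$. Bernstein's inequality in time gives $\n v_{L^\infty L^6[\rho]}\les\e\rho^{-1/2}$. The pointwise bound follows by interpolation with $H^2$.
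\end{proof}

\section{Localization of the remainder}

We now begin the proof of Theorem \ref{thm2}. If $\eta=0$, the conclusion follows from \eqref{mod}. So if the theorem fails, there is a sequence of solutions $v=Q[z]+\eta$ as in its statement, with $\e\to0$, $|z(t)|\asymp\e$ and
\[
0<M:=\sup_{t,x}e^{-r/4}|\eta|\les\e,\qquad L:=\log(1/M)\to\infty .
\]
We omit the index of the sequence, and every statement is meant for large index. We write $X\ple Y$ if $X\le M^{-\de}Y$ for each fixed $\de>0$. A quantity is \emph{negligible} if it is $O(M^p)$ for each fixed $p$.

By Lemmas \ref{gs} and \ref{reg}, each time derivative of $\eta$ is bounded in $H^2$. By elliptic regularity each space-time derivative is bounded on $r\ge1$. So, by interpolation, a bound $\ple M^p$ in $L^2$ on a unit cube in $r\ge1$ implies the same pointwise bound for each derivative. Time frequencies above $M^{-\de}$ are negligible. We use these facts freely. By \eqref{mod},
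\begin{equation}\label{eta}
(D-H)\eta=\sigma|\eta|^2\eta+f_0,\qquad|f_0|\les Me^{-r/2}.
\end{equation}

\subsection{Generation of frequencies}

Let $R$ be dyadic with $L\les R\le L\log L$. Define
\begin{gather*}
\n w_X=\sup_{\rho\ge R}\Big(\n w_{L^2L^6[\rho]}+\sup_{\tau\rho\ge1}(\tau\rho)^{1/2}\n{w_\tau}_{L^2L^6[\rho]}\Big),\\
\n F_Y=\sup_{\rho\ge R,\ \tau\rho\ge8}(\tau\rho)^{1/2}\n{F_\tau}_{L^1L^2[\rho]} .
\end{gather*}
Lemma \ref{reg} gives $\n\eta_X\les\e$. By Bernstein's inequality, $\n w_{L^4L^6[\rho]}\les\rho^{-1/4}\n w_X$. In a cubic term of frequency $\tau$, one factor has frequency at least $\tau/16$. Hence
\begin{equation}\label{tri}
\n{w_1w_2\bar w_3}_Y\les R^{-1/2}\n{w_1}_X\n{w_2}_X\n{w_3}_X .
\end{equation}

Let $\tau_0=C/R$ with $C$ large. Take a partition of unity $\sum_j\chi(\cdot-j)=1$ with $\chi\in C_c^\infty(-1,1)$. For $J\ge2$ put $P_j=\chi(D/\tau_0-j)$ if $|j|<J$, and $P_J=1-\sum_{|j|<J}P_j$. Fix $|j|\ge2$ and consider $w=(P_j\eta)_\tau$. Let $x$ and $y$ be the suprema of $(\tau\rho)^{1/2}S_\rho$ and $(\tau\rho)^{1/2}N_\rho$ over $\rho\ge R$. Let $s_\tau$ and $n_\tau$ be the same suprema over $R/32\le\rho\le R$. Then $x<\infty$ by Lemma \ref{reg}, and Lemma \ref{lin} gives $x^2\les y^2+n_\tau s_\tau+e^{-c\sqrt\tau R}s_\tau^2$. Therefore
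\begin{equation}\label{leak}
\n{P_j\eta}_X\les\n{P_j(|\eta|^2\eta)}_Y+I_j,\qquad
I_j=\n{P_jf_0}_Y+\sup_\tau\big(n_\tau s_\tau+e^{-c\sqrt\tau R}s_\tau^2\big)^{1/2}.
\end{equation}

\begin{lemma}\label{cas}
Fix $p\ge p_0>0$. Suppose that $I_j\ple M^{p_0}$ for all $|j|\ge2$, and that for each fixed $\mu'>0$ we have $I_j\ple M^p$ when $|j|\tau_0\ge\mu'$, uniformly in $J\les R$. Then $|\eta_{\ge\mu}|\ple M^p$ on $r\ge R$ for each fixed $\mu>0$.
\end{lemma}
\begin{proof}
Fix $0<\de<p_0$. Let $J_*=\lfloor\mu/4\tau_0\rfloor$ and $\gamma=(p-\de)L/J_*$, so that $1/\log L\les\gamma\les1$. For $J\le J_*$ put $X_J=\sum_je^{\gamma|j|}\n{P_j\eta}_X$. The first hypothesis applies if $\gamma|j|\le(p_0-\de)L$, and the second applies otherwise. Together they give $e^{\gamma|j|}I_j\ple M^\de$.

The pieces $j_1,j_2,j_3$ of $\eta$ contribute to $P_j(|\eta|^2\eta)$ only if $|j|\le|j_1|+|j_2|+|j_3|+4$. The sum over these $j$ and the norm of $P_J$ cost only powers of $\log R$. So \eqref{tri} and \eqref{leak} give
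\[
X_J\les\e+R^{-1/4}X_J^3+M^{\de/2}.
\]
Also $X_2\les\e$ and $X_{J+1}\les X_J$. By induction, $X_J\le1$ for all $J\le J_*$. For $J=J_*$ this gives $\n{P_J\eta}_X\le M^{p-\de}$, and $\eta_{\ge\mu}=(P_J\eta)_{\ge\mu}$.
\end{proof}

As a first application, take $\de L/2\le R\le\de L$. On $r\le4R$ we have $|\eta|\le M^{1-\de}$, so all $I_j\ple M^{1-\de}$. Since $\de$ is arbitrary, for each fixed $\mu>0$
\begin{equation}\label{hi}
|\eta_{\ge\mu}|\ple M\quad\text{on }\R\times\R^3.
\end{equation}

\subsection{Propagation of smallness}

\begin{lemma}\label{uc}
There is $K\to\infty$ such that $|\eta|\ple M$ on $r\le KL$.
\end{lemma}
\begin{proof}
By a diagonal argument it suffices to treat a fixed $K$. Given $\de>0$, choose $\lambda=\de'L$ with $(2K/\de)^\lambda\le M^{-\de}$. Then choose a constant $K'$ with $(2K/K')^\lambda\le M$, and then $\mu\ll(\de'/K')^2$. Let $\chi(r)$ be supported in $[\de L/2,2K'L]$ and equal to $1$ on $[\de L,K'L]$. Apply \eqref{id} with
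\[
f=\theta_L\chi\eta_{<\mu},\qquad a=r^2,\qquad\varphi=-\lambda\log r+\frac{\lambda r}{4K'L}.
\]
The angular term vanishes. On the support of $\chi$,
\[
a'+4a\varphi'\le-\lambda r,\qquad a'(DW,W)\le8K'L\mu\n W^2,\qquad(aU)'\le2-\frac{\lambda^2}{4K'L}.
\]
It follows that $\n W\les L^{1/2}\n G$ in $L^2$.

Take the supremum over the translates of $\theta_L$. The resulting norm is translation invariant in time, so the frequency cutoffs are bounded in it. By Lemma \ref{reg}, $|\eta|^2\les\e^2L^{-1/2}$ on the support of $\chi$. So the term $|\eta|^2\eta_{<\mu}$ is absorbed, and so is the term with $\theta_L'$. By \eqref{eta} and \eqref{hi}, the terms $f_0$ and $|\eta|^2\eta_{\ge\mu}$ and the inner commutator are $\ple M^{1-\de}$. The outer commutator is bounded. Hence
\[
\n W\ple e^{\varphi(\de L/2)}M^{1-\de}+e^{\varphi(K'L)}.
\]
Dividing by $e^{\varphi(KL)}$, we find $|\eta_{<\mu}|\ple M^{1-2\de}$ on $\de L\le r\le KL$. With \eqref{hi} this proves the lemma.
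\end{proof}

\begin{lemma}\label{far}
If $\mu>0$ is fixed and $R/L\to\infty$, then $\eta_{\ge\mu}$ is negligible on $r\ge R$.
\end{lemma}
\begin{proof}
We show by induction on $p$ that $|\eta_{\ge\mu}|\ple M^p$ on $r\ge R$, for all such $\mu$ and $R$. The case $p=1$ is \eqref{hi}. For the inductive step, decrease $R$ so that it is dyadic, $R\le L\log L$, and $|\eta|\ple M$ on $r\le4R$. Then $f_0$ is negligible on $r\ge R/32$, and all $I_j\ple M$. If $|j|\tau_0\ge\mu'$, the induction hypothesis and \eqref{para} give $s_\tau\ple M^p$ and $n_\tau\ple M^{p+2}$, while $e^{-c\sqrt\tau R}$ is negligible. So $I_j\ple M^{p+1}$, and Lemma \ref{cas} applies.
\end{proof}

\section{Rigidity}

In this section we complete the proof of Theorem \ref{thm2}. Subsection 5.1 extracts an approximate solution of the linearized equation whose square does not radiate. The other two subsections show that no such solution exists.

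\subsection{The linearized equation}

Choose $R$ with $R/L\to\infty$ and $R\le L^2$, such that $|\eta|\ple M$ on $r\le2R$. After a time translation and a change of phase, $\sup_xe^{-r/4}|\eta(0)|\ge M/2$ and $z(0)>0$. From now on $z=z(0)$, $Q=Q[z]$ and $E=E[z]$. Put $w=e^{iEt}v-Q$ and $\bw=(w,\bar w)$. Then $\cL\bw=-\sigma\bN$, where $\bN=(N_1,\bar N_1)$,
\[
N_1=Q(w^2+2|w|^2)+|w|^2w,\qquad
\cL=\begin{pmatrix}H-E-D&0\\0&H-E+D\end{pmatrix}+\sigma Q^2\begin{pmatrix}2&1\\1&2\end{pmatrix}.
\]
The right side of the second line of \eqref{mod} is $O(\e M^2)$. Hence
\begin{equation}\label{drift}
w=e^{iEt}\eta+O(\e M^2\jb t^2e^{-0.9r}),\qquad|\Im(w,\pd_{z_j}Q)|\les\e M^2\jb t^2 .
\end{equation}
For $\bp=(p,q)$ we write
\[
\bB(\bp)=(p^2+2pq,\ q^2+2pq),\qquad\n\bp_*=\n{e^{-r/4}\bp}_{L^2H^2}.
\]

\begin{lemma}\label{red}
There are $c>0$, $N=o(L)$, and functions $\bp\in L^2H^2$, $\bF\in L^1H^2$ supported in $r\le R$, with spectra in $[0.72,1.03]$ and $[1.3,2.3]$ respectively, such that:
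\begin{enumerate}
\item[(a)] $\n\bp_*=1$ and $\n\bp_{L^2H^2}\le M^{-1}$.
\item[(b)] $\cL\bp=\be+\be'$, where $\n\be\le M^c$ and $\n{\be'}\le M^{-1}$ in $L^2L^2$, and $\be'$ is supported in $r\ge R/2$. The second component of $\be'$ is negligible, and so is $1_{|E+D|\ge\mu}\be'$ for each fixed $\mu>0$.
\item[(c)] $\n{\jb r^{10}(\cL\bF+\sigma z^{-1}Q\bB(\bp))}_{L^1L^2}\le M^c$.
\item[(d)] $\n{\Pi_{>N}\bp}_*\le M^c$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $T=M^{-1/100}$, center $\theta_T$ at $t=0$, and put $\tn f=\n{\theta_Tf}_{L^2(\R\times\{r\le R\})}$. We have $|w|\ple M$ for $|t|\le M^{-1/2}$ and $r\le2R$. Times $|t|\ge\frac12M^{-1/2}$ contribute $O(M^{40})$ to all the norms below. Write $1=P_0(D)+\sum_\pm(P+P_\infty)(\pm D)$, with smooth real symbols supported in $[-0.74,0.74]$, $[0.73,1.02]$ and $[1.01,\infty)$ respectively. Let $\chi=\chi_0(r/R)$ and $(p,q)=P\bw$.

By Lemma \ref{far} and \eqref{drift}, the functions $P_0\bw$, $P_\infty\bw$ and $q$ are negligible on $r\ge R/2$. We multiply each by $\theta_T\chi$ and estimate it from its equation, absorbing the term with $\theta_T'$. For $P_0\bw$, we use that $H-E\mp D\ge0.005$ on $\phi_0^\perp$, while the $\phi_0$ component is controlled by \eqref{drift}. For $P_\infty\bw$, we use \eqref{rel} in the first component and $H-E+D\ge\frac12$ in the second. This gives
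\begin{equation}\label{up}
\n{\mathbf f}_{L^2L^2}\les R^{3/2}\n{\cL\mathbf f}_{L^2L^2}
\end{equation}
for all $\mathbf f$ supported in $r\le R$ with spectrum in $[-E,\infty)$. For $q$, we use the second equation alone. Since $\tn\bN\ple\e M^2T^{1/2}$ and $M\les\e$, the outcome is
\begin{equation}\label{app}
\tn{w-p-\bar q}\ple\e M^{1.9},\qquad\tn q+\tn{w-p}\ple\e^2M^{0.9}.
\end{equation}
Put $\mathfrak m=\tn{e^{-r/4}P\bw}$. Then $M\ple\mathfrak m$. Otherwise $\tn{e^{-r/4}w}\le M^{1+\de}$ along a subsequence, for some $\de>0$. Interpolation in time and elliptic regularity would then give $e^{-r/4}|w(0)|\ple M^{1+\de}$ on $r\le R/2$, although $w(0)=\eta(0)$.

Let $P'$ equal $1$ on $[1.4,2.1]$ and be supported in $[1.35,2.2]$. It annihilates $|p|^2p$. Of the quadratic terms in $p+\bar q$ and its conjugate, it keeps exactly $\bB(p,q)$. So \eqref{app} gives
\[
\tn{\cL P'\bw+\sigma Q\bB(p,q)}\ple\e^2M^{2.9},
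\]
and then $\tn{P'\bw}\ple\e M\mathfrak m$ by \eqref{up}. Now set
\[
\bp=\theta_T\chi P\bw/\mathfrak m,\qquad\bF=\theta_T^2\chi P'\bw/(z\mathfrak m^2),
\]
and let $\be'$ be the commutator with $\chi$. The terms with $\theta_T'$ are $\ple T^{-1/2}$ in both (b) and (c); in (c) we use the Cauchy--Schwarz inequality in time. The other errors are smaller. By elliptic regularity $\n\bp_*\asymp1$, and we normalize. This gives (a), (b) and (c).

For (d), by a diagonal argument it suffices to show $\n{\Pi_{\ge\de L}\bp}_*\ple M^c$ for each fixed $\de$. Let $K=\de e^{20/\de}$ and $\mu\ll(\de/K)^2$. For the part with $E+D\ge\mu$, use \eqref{up}. For the part with $E+D\le-\mu$, use that $\cL\ge\mu/2$ in degrees $\ell\ge\de L$. For the rest, the centrifugal term gives $\cL\ge\de^2L^2/2r^2$ on $r\le2KL$. Pair the equation with $\omega^2\bp$, where $\omega=\chi_0(r/2KL)(1+r/\de L)^{-\de L/4}$. On $r\le KL$ we have $e^{-r/4}\le\omega\le1$ and $|\omega'|\le\de L\omega/4r$. On $r\ge KL$ we have $\omega+|\omega'|\les M^5$. The bound follows.
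\end{proof}

The operator $e^{yD}$, $y\in\R$, commutes with $\cL$ and satisfies $e^{yD}(fg)=e^{yD}f\cdot e^{yD}g$. By a \emph{tilt} we mean applying it to $\bp$ and $\bF$, and rescaling them so that $\n\bp_*=1$. This preserves Lemma \ref{red}, with all bounds multiplied by $Ce^{C|y|}$.

We may assume $N\to\infty$. Choose $\mu\to0$, $A\to\infty$, $\Lambda$ and $\Lambda'$ so that
\[
\Lambda=o(L),\qquad\Lambda'=o(\mu^2\Lambda),\qquad N\log A=o(\Lambda').
\]
We write $\fo$ for any quantity that is $O(e^{-C\Lambda'})$ for each fixed $C$. Tilt by a $y$ that maximizes $e^{-y^2/\Lambda}\n{e^{yD}\bp}_*$. Then $|y|\les\Lambda$. With $\lambda_0=2y/\Lambda$, the tilted function satisfies $\n{e^{u(D-\lambda_0)}\bp}_*\le e^{u^2/\Lambda}$ for all real $u$. So its part with $|D-\lambda_0|>\mu$ has norm at most $2e^{-\mu^2\Lambda/4}$.

Replace $\bp$ by $1_{|D-\lambda_0|\le\mu}\Pi_{\le N}\bp$. Then (b) and (c) hold with $\fo$ in place of $M^c$, and with $M^{-2}$ in place of $M^{-1}$. This remains true after any further tilt with $|y|\les\Lambda'$. Passing to a subsequence, we may assume $E+\lambda_0\to\tau_\infty\ge-0.28$.

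For $f$ with spectrum in $[1.3,2.3]$, define its radiation in degree $d$ by
\[
\cR_df(t,\omega)=\int_0^\infty g_{d,E+D}(r)\,\Pi_df(t,r\omega)\,r^{d+2}dr .
\]
Bounds for $\cR_d$ in $L^1_t$ follow from \eqref{tb}. Since $\bF=(F_1,F_2)$ has compact support in $x$, we have $\cR_d(H-E-D)F_1=0$. Thus
\begin{equation}\label{rad}
\cR_d\big[z^{-1}Q(p^2+2pq)+Q^2(2F_1+F_2)+\fo\big]=0,
\end{equation}
where the error is measured as in (c). The operator $\jb r^{-4}(H-\tau-i0)^{-1}\jb r^{-4}$ is a $C^2$ function of $\tau>0$ with values in the bounded operators on $L^2$ \cite{JMP}. On our compact frequency range it is therefore a multiplier on $L^1L^2$. Inverting the diagonal part of $\cL$ and absorbing the terms with $Q^2$, we get
\begin{equation}\label{lap}
\n{\jb r^{-4}\Pi_d\bF}_{L^1L^2}\les\n{\jb r^4z^{-1}Q\,\Pi_d\bB(\bp)}_{L^1L^2}+\fo .
\end{equation}

\subsection{Bounded angular momentum}

Below, $h_\ell(t,x)$ denotes an $L^2$ function of $t$ with values in the homogeneous harmonic polynomials of degree $\ell$.

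\begin{lemma}\label{fin}
Suppose $\tau_\infty=0$ and $\ell_*$ is fixed, or $\tau_\infty=-1/n^2$ and $\ell_*<n$. Then it is impossible that $q=o(1)$ and $p=\sum_{\ell\le\ell_*}g_{\ell,\tau_\infty}h_\ell+o(1)$ in the norm $\n\cdot_*$.
\end{lemma}
\begin{proof}
We may take the $h_\ell$ to have the same spectrum as $p$. Pass to a subsequence along which their norms converge, and let $\ell$ be the largest degree with a nonzero limit. By \eqref{rad} and \eqref{lap}, $\cR_{2\ell}[\phi_0g_{\ell,\tau_\infty}^2h_\ell^2]\to0$ in $L^1_t$. The spectrum of $E+D$ on $h_\ell^2$ shrinks to the point $1+2\tau_\infty$. So Lemma \ref{pos} gives $\Pi_{2\ell}(h_\ell^2)\to0$ in $L^1_t$.

On the other hand $\n{\Pi_{2\ell}(h^2)}\ge c\n h^2$ for harmonic $h$ of degree $\ell$. Indeed, if $\Pi_{2\ell}(h^2)=0$, then the irreducible polynomial $|x|^2$ divides $h^2$. It then divides $h$, so $h=0$. This is a contradiction.
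\end{proof}

If $\tau_\infty\ne0$, then $\be'$ is negligible. The case $\tau_\infty>0$ contradicts \eqref{up}. If $\tau_\infty<0$, then $q\to0$ in $L^2H^2$ and $(H-E-D)p\to0$ in $L^2L^2$. So $p$ is within $o(1)$ of its projection onto the kernel of $H-\tau_\infty$, and Lemma \ref{fin} excludes this. Therefore $\tau_\infty=0$.

Choose $\vartheta\to0$ so slowly that $|E+D|\le\vartheta^2$ on the spectrum of $\bp$, that $\vartheta R/L\to\infty$, and that $|Q|\les\e e^{-(1-\vartheta)r}$. By duality from \eqref{rel}, on this spectrum $H-E-D$ has a right inverse $\mathcal G$ with $\n{\jb r^{-3/2}e^{-\vartheta r}\mathcal Gf}\le\n{e^{-\vartheta r}f}$ in $L^2L^2$. We take the solution of least norm, so that $\mathcal G$ commutes with rotations and time translations. The function
\[
p^0=p+\mathcal G\big(\sigma Q^2(2p+q)-e_1-e_1'\big)
\]
solves $(H-E-D)p^0=0$. Hence $p^0=\sum_{\ell\le N}g_{\ell,E+D}(r)h_\ell$. By the second equation in (b) and elliptic regularity, the correction $\mathbf c=(p-p^0,q)$ satisfies
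\begin{equation}\label{corr}
\n{\jb r^{-3/2}e^{-\vartheta r}\Pi_\ell\mathbf c}_{L^2H^2}\les\n{Q^2\Pi_\ell\bp}_{L^2L^2}+\fo .
\end{equation}
In particular $\n{\mathbf c}_*\to0$. All of this survives a tilt with $|y|\les\Lambda'$.

Write a harmonic of degree $\ell$ on $S^2$ as $h=(4\pi/(2\ell+1))^{1/2}\sum_my_mY_{\ell m}$. Let $y_m(O)$ be the coefficients of $h\circ O$, for $O\in SO(3)$. Define functions on $SO(3)$ by
\[
h^{(i)}=c_\ell^{1/2}y_{\ell-i},\qquad h^\sharp=h^{(0)},\qquad c_\ell=4^{-\ell}\binom{2\ell}\ell .
\]
By Schur's relations the $h^{(i)}$, $0\le i\le2\ell$, have the same $L^2$ norm, and different degrees give orthogonal functions. This norm equals $\n h_{L^2(S^2)}$ up to a power of $\jb\ell$. From now on $\n{h_\ell}$ is the norm of $h_\ell^\sharp$ in $L^2(\R\times SO(3))$.

We select a dominant degree in the way the central index is chosen in Wiman--Valiron theory. Maximize
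\[
e^{-s/A-y^2/\Lambda'}\Big(\sum_\ell s^{2\ell}\n{e^{yD}h_\ell}^2\Big)^{1/2}\qquad\text{over }s\ge A,\ y\in\R .
\]
At a maximum, $\ell_0:=s/A\le N$ and $|y|\les\Lambda'$. Tilt by this $y$, and put
\[
Z^2=\sum s^{2\ell}\n{h_\ell}^2,\qquad u_\ell=s^\ell h_\ell/Z,\qquad\lambda_1=2y/\Lambda'.
\]
Comparison with $s=A\max(\ell,1)$ gives $\ell!\,\n{h_\ell}\les(e/A)^\ell Z$. By \eqref{gb}, $\n{\Pi_\ell p^0}_*\les C^\ell\ell!\,\n{h_\ell}$. Since $\n{p^0}_*\to1$, it follows that $Z\gtrsim1$. Maximality also gives, for $\alpha\ge-\log\ell_0$ and $\beta\in\R$,
\begin{equation}\label{con}
\sum_\ell e^{2\alpha(\ell-\ell_0)}\n{e^{\beta(D-\lambda_1)}u_\ell}^2\le\exp\big(2\ell_0(e^\alpha-1-\alpha)+2\beta^2/\Lambda'\big).
\end{equation}
In particular
\begin{equation}\label{poi}
\n{u_\ell}\les e^{-\ell_0}(e\ell_0/\ell)^\ell .
\end{equation}

Suppose that $\ell_0$ is bounded along a subsequence. By \eqref{poi}, we may assume $\n{u_{\ell_*}}\gtrsim1$ for some fixed $\ell_*$. Then $Z\les s^{\ell_*}$, and
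\[
\n{\Pi_{>\ell_*}p^0}_*\les Z\sum_{\ell>\ell_*}(C/s)^\ell\to0 .
\]
This contradicts Lemma \ref{fin}. Therefore $\ell_0\to\infty$.

\subsection{Large angular momentum}

Apply to \eqref{rad} the operator
\[
\mathcal Tf=Z^{-2}\sum_d\chi_0\Big(\frac{d-2\ell_0}{\ell_0^{3/4}}\Big)\,\frac{s^d\,\chi_0((D+2E)/\mu_1)}{B_*(d,D+2E)}\,(\cR_df)^\sharp ,\qquad\mu_1=4\vartheta^2+\ell_0^{-1}.
\]
We measure the result in $L^1(\R\times SO(3))$. The frequency cutoff equals $1$ on the spectrum of $(p^0)^2$. By Lemma \ref{sad} and Cauchy's estimates, the cutoff divided by $B_*$ is a multiplier on $L^1_t$ of norm at most $e^{o(\ell_0)}2^{-d}(d!)^{-2}$. We will show that $\mathcal T[Q_\infty(p^0)^2]$ has norm $1+o(1)$, and that all the other terms of \eqref{rad} give $o(1)$. In view of \eqref{Qinf}, this contradiction proves Theorem \ref{thm2}.

\medskip\noindent{\bf (I) The error terms}\smallskip

The terms $\fo$ contribute at most $(CA)^{3N}\fo=o(1)$. The rest is a sum over pairs of degrees $(\ell,\ell')$ with $n=\ell+\ell'\ge d$. We write $\lessapprox$ for an inequality that holds up to a factor $C_\de e^{\de n}$, for every $\de>0$.

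On the unit shell at radius $r$, the $L^2_tL^\infty_x$ norm of $\Pi_\ell p^0$ is $\lessapprox(r+1)^\ell e^{\vartheta r+3\sqrt r}\n{h_\ell}$, by \eqref{gb}. By \eqref{corr}, that of $\Pi_\ell\mathbf c$ is $\lessapprox\jb r^2e^{\vartheta r}2^{-\ell}\ell!\,\n{h_\ell}$, apart from $\fo$. Use the second bound in \eqref{tb}, where now $k\to1$, and sum over the shells. The pair $(\ell,\ell')$ then contributes
\[
\lessapprox2^dd!\,n!\,\n{h_\ell}\n{h_{\ell'}}
\]
to $\cR_d[Q_\infty(p^0)^2]$. Each of the other terms obeys this bound with the extra factor $2^{-\min(\ell,\ell',d)}$. For the terms containing $\mathbf c$ this follows from the bound above. For $z^{-1}Q-c_*Q_\infty$ it follows from \eqref{Qinf}. For $Q^2\bF$ it follows from \eqref{lap} and the first bound in \eqref{tb}.

After we apply $\mathcal T$, by \eqref{poi} the bound becomes
\[
\frac{n!}{d!}s^{d-n}\n{u_\ell}\n{u_{\ell'}}\lessapprox2^{-n}\binom n\ell\Big(\frac2A\Big)^{n-d}.
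\]
Write $n-d=2j$. The sum of these bounds outside the box
\begin{equation}\label{box}
|\ell-\ell_0|,\ |\ell'-\ell_0|,\ j\le\de_0\ell_0
\end{equation}
is exponentially small in $\ell_0$. Inside the box the extra factor is exponentially small. So only the part of $\mathcal T[Q_\infty(p^0)^2]$ in \eqref{box} remains.

\medskip\noindent{\bf (II) The main term}\smallskip

Let $h,h'$ be harmonics of degrees $\ell,\ell'$. We use the Clebsch--Gordan series for their product, and the closed formulas for $\jb{\ell0\,\ell'0|d0}$ and $\jb{\ell m\,\ell'm'|dd}$ \cite[Sections 5.6, 8.5]{VMK}. They give
\[
(\Pi_d(hh'))^\sharp=\sum_{i+i'=2j}(-1)^{j+i}\gamma_{j,i}\,h^{(i)}h'^{(i')},
\]
where $\gamma_{j,i}>0$ and
\[
\gamma_{j,i}^2=\binom{2j}i\frac{c_jc_dc_{\ell-j}c_{\ell'-j}}{c_{d+j}c_\ell c_{\ell'}}\cdot\frac{(2d+1)\,(2d+1)!}{(2d+2j+1)\,(2d+2j+1)!}\cdot\frac{(2\ell-i)!\,(2\ell'-i')!}{(2\ell-2j)!\,(2\ell'-2j)!}.
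\]
Note that $\gamma_{0,0}=1$. For fixed $j$ and $i$, $\gamma_{j,i}^2$ is a constant at most $4^j$ times a ratio of two products with the same number $O(j)$ of linear factors in $(\ell,\ell')$. Each factor has size comparable to $\ell_0$. So $\gamma_{j,i}$ is holomorphic and bounded by $C^j$ on the complex domain of Lemma \ref{sad}.

Let $u^{(i)}=\sum u_\ell^{(i)}$, summed over $|\ell-\ell_0|\le\de_0\ell_0$. Apart from the cutoff in $d$, the main term is a sum over $j$ and $i$ of bilinear multipliers applied to $(u^{(i)},u^{(i')})$. Their symbols in $(\ell,\tau,\ell',\tau')$ are
\[
m_{j,i}=\pm s^{-2j}\gamma_{j,i}B/B_* .
\]
Divide the plane of $\big((\ell-\ell_0)/\sqrt{\ell_0},\ \sqrt{\Lambda'}(\tau-E-\lambda_1)\big)$ into unit squares, with centers $\nu\in\mathbb Z^2$. By \eqref{con}, the piece of $u^{(i)}$ in the square $\nu$ has $L^2$ norm $O(e^{-c|\nu|^2})$. Recall that $\ell_0=o(\Lambda')$ and $s=A\ell_0$. So on the complex polydisc of radius $2$ about $(\nu,\nu')$, Lemma \ref{sad} gives
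\[
|m_{0,0}-1|\le e^{o(1)\jb{(\nu,\nu')}^2}-1,\qquad|m_{j,i}|\le(C/A)^{2j}e^{o(1)\jb{(\nu,\nu')}^2}.
\]
Expand each symbol in its Taylor series about $(\nu,\nu')$. Each monomial acts on the two factors separately, so Plancherel's theorem and the Cauchy--Schwarz inequality apply. The norm from $L^2\times L^2$ to $L^1$ on a pair of squares is therefore at most a constant times the supremum on the polydisc. Summing over $\nu,\nu',j,i$, we obtain $(u^\sharp)^2+o(1)$ in $L^1$.

Finally, $h^\sharp$ transforms by the character of order $d$ under rotations about the vertical axis, if $h$ has degree $d$. So the cutoff in $d$ is a convolution over this circle, uniformly bounded on $L^1$. It changes $(u^\sharp)^2$ by $o(1)$, since $u^\sharp$ is concentrated where $|\ell-\ell_0|\le\ell_0^{2/3}$. As $\n{(u^\sharp)^2}_{L^1}=\n{u^\sharp}_{L^2}^2\to1$, the proof of Theorem \ref{thm2} is complete. \qed

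\section{Appendix: the resonant integrals}

\begin{proof}[Proof of Lemma \ref{sad}]
We work first in the larger polydisc $|\ell-\ell_0|,|\ell'-\ell_0|,|j|\le\de\ell_0$, $|\tau|,|\tau'|\le\de$, with $\de$ small and fixed. Insert \eqref{kum} with $\zeta=e^{i\phi}$, $0<\phi<\pi$. For each $\zeta$ rotate the $r$ integral to the ray $r=2\ell_0\varrho/(1-i\zeta)$, $\varrho>0$, on which $|\arg r|\le\pi/4$. This is allowed by \eqref{gb}, since in this sector $Q_\infty=e^{-k_0r}(2k_0r)^{1/k_0-1}(1+O(1/|r|))$. We get
\[
B=C_{d,k}(2\ell_0)^{2d+2j+3}\iint e^{2\ell_0S}\,d\varrho\,d\phi,
\]
where $S$ is a perturbation of
\[
S_0=-\varrho+2\log\varrho+\log\frac{\sin\phi}{1+\sin\phi}.
\]
This real function has a unique maximum, at $(2,\pi/2)$. The maximum is nondegenerate and its value is $\log2-2$.

By \eqref{gb}, $\Re S\le S_0+O(\de)(1+\varrho+|\log\varrho|+|\log\sin\phi|)$. So the complement of a fixed neighborhood of the maximum contributes an exponentially smaller amount. Next, $y=-g_{\ell,\tau}'/g_{\ell,\tau}$ solves
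\[
y(r)=\int_0^1t^{2\ell+2}\big(ry(rt)^2+\tau r+2/t\big)dt .
\]
By contraction, $|y|\les|\tau|+1/\ell_0$ for complex $|r|\le10\ell_0$. So in that disc
\begin{equation}\label{logg}
\log g_{\ell,\tau}=O(|\tau|\ell_0+1).
\end{equation}
Hence $S$ is holomorphic, and $S-S_0=O(\de)$, in a fixed complex neighborhood of the maximum. It has a unique critical point there. Moving the contour through that point, Laplace's method gives $\iint e^{2\ell_0S}=\ell_0^{-1}e^{2\ell_0S_c}(c+O(\de))$, where $S_c$ is the critical value and $c>0$. Thus $B\ne0$, and $\Theta=\log(\ell_0^{-2d-2j}B)$ is holomorphic and $O(\ell_0)$. Letting $\de\to0$ gives the size of $B_*$.

Now take $\de_0\ll\de$ and hold $d$ and $\tau+\tau'$ fixed. By Cauchy's estimates $\pd_j\Theta=O(1)$. At $j=0$, $\Theta$ is an even function of $(\ell-\ell',\tau-\tau')$. Its mixed second derivative is $O(1)$, and its second derivative in $\tau-\tau'$ is $O(\ell_0)$. The variable $\ell-\ell'$ enters only through $g_{\ell,\tau}g_{\ell',\tau'}$. So by \eqref{logg} it changes $\Theta$ by $o(\ell_0)$ when $\tau,\tau'=o(1)$, and the second derivative in this variable is $o(1/\ell_0)$. Taylor's formula completes the proof.
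\end{proof}

\begin{proof}[Proof of Lemma \ref{pos}]
The notation in this proof is local. Put $m=\ell+1$, $N=2m-1$, $s=1+2/m$ and $k^2=1+2\tau$, and let $n=\infty$ if $\tau=0$. The integral is $\int_0^\infty fu\,dr$, where
\[
g=g_{\ell,\tau},\qquad f=r^Ne^{-r}g^2,\qquad u=r^Ng_{2\ell,k^2}.
\]
We treat it as an alternating series up to the first zero of $g$, and estimate the rest in absolute value.

\smallskip\emph{Step 1: the function $u$.} Let $z_1$ be its first positive zero. The function $y=-g_{2\ell,k^2}'/g_{2\ell,k^2}$ solves $y'=y^2-2(Ny-1)/r+k^2$ with $y(0)=1/N$. By comparison,
\[
y\ge\frac1N+br\ \text{ on }[0,z_1),\quad b=\frac{k^2+N^{-2}}{2N+1};\qquad y\le\frac{1+r}N\ \text{ on }[0,N-1].
\]
On $[N-1,N]$ we have $y'\le(y-1)^2+2$, so $z_1>N$. In the variable $x=\log r$, the function $\tilde u=u/\sqrt r$ solves $\tilde u_{xx}+(k^2r^2+2r-(N-\frac12)^2)\tilde u=0$. The coefficient is increasing. By Sturm's theorem each arch of $|\tilde u|$, reflected in its left endpoint, lies under the preceding arch. In particular
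\[
|u|\le U\sqrt r,\qquad U:=\max_r\,r^{N-1/2}e^{-r/N-br^2/2}.
\]

\emph{Step 2: the function $g$.} It is a Laguerre or Bessel function with positive zeros $r_1<r_2<\cdots$, and $e^{r/m}g=\prod(1-r/r_i)e^{r/r_i}$. Its first Taylor coefficients give
\[
\sum r_i^{-2}=\frac{m^{-2}+\tau}{2m+1}\le\beta:=\frac1{m^2(2m+1)},\qquad\sum r_i^{-3}\le\frac\beta{m(m+1)}.
\]
Hence $r_1\ge x_m:=(m^3(m+1)(2m+1))^{1/3}$. The function $e^{r/m}g$ is nonincreasing and at least $1-\beta r^2$ on $[0,r_1]$, and $r_1|g'(r_1)|\le e^{1-r_1/m}$.

If $n=m$, then $r_1=\infty$. Otherwise $n\ge m+1$, and $k^2\ge1-2/(m+1)^2$. In that case $g^2+g'^2/(\tau+2/r)$ decreases for $r\le y_m:=(2-\frac1{2m})(m+1)^2$. On the first negative arch in this range, $r^{2m}g'$ increases. So $|g|\le r_1|g'(r_1)|/N$ for $r_1\le r\le y_m$. Also $|g|\le1$ everywhere \cite[18.14.8, 10.14.4]{DLMF}. In terms of the incomplete gamma function,
\[
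\int_{r_1}^\infty f|u|\le UT,\qquad T:=\frac{e^{2-2x_m/m}}{N^2}\,\Gamma(N+\tfrac32,x_m)+\Gamma(N+\tfrac32,y_m).
\]

\emph{Step 3: the case $m\ge2$.} We have $\int_0^{r_1}fu\,dr=\int\omega\tilde u\,dx$ with $\omega=r^{3/2}f\,1_{r\le r_1}$. For $z\ge N$ and $\xi\ge0$,
\[
\omega(ze^\xi)\le e^{(2N+3)\xi-2sz\sinh\xi}\,\omega(ze^{-\xi})\le e^{-3\xi}\omega(ze^{-\xi}).
\]
So each negative arch is outweighed by the arch before it. This settles the case $n=m$. Keeping only the surplus of the first arch, we obtain
\begin{gather*}
\int_0^{r_1}fu\ge\int_{N-2}^{N-1}J\,dr\ge\sqrt{J(N-2)J(N-1)}=:P,\\
J(r)=r^{2N}e^{-(s+1/N)r-r^2/2N}(1-\beta r^2)^2\big(1-(r/N)^3\big),
\end{gather*}
since $J$ is log-concave. It remains to check that $UT<P$. Direct evaluation gives
\[
\begin{array}{c|cccc}
m&2&3&4&5\\\hline
U\le&3.3&216&3.5\cdot10^4&1.1\cdot10^7\\
T\le&0.028&0.037&0.08&0.23\\
P\ge&0.099&40&8\cdot10^4&6\cdot10^8
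\end{array}
\]
For $m\ge6$ we have $N\ge11$, $x_m\ge\max(2.4N,4.49m)$, $y_m\ge7N$ and $\beta N^2\le\frac13$. Also $(1-2/N)^{2N}\ge e^{-4.42}$ and $k^{-(N-1/2)}\le1.29$. Using $\Gamma(a,x)\le x^ae^{-x}/(x-a+1)$, we find
\[
U\le1.4\,N^{N-1/2}(0.86)^N,\qquad T\le0.003\,N^{N-3/2}(0.22)^N,\qquad P\ge0.0006\,N^{2N-1}e^{-3N/2}.
\]
So $UT/P\le7(0.85)^N/N<1$.

\smallskip\emph{Step 4: the case $m=1$.} Here $y\le1/(1-r)$ by comparison, so $u\ge r(1-r)$ on $[0,1]$. Thus
\[
\int_0^1fu\ge\int_0^1r^2(1-r)(1-\tfrac23r^2)e^{-3r}dr>0.0136 .
\]
We have $U\le(2e)^{-1/2}<0.43$ and $1.817\le r_1\le2$. On $[1,r_1]$, Sturm's theorem gives $g\le(1-r/2)e^{-r/2}$, so $\int_1^{r_1}\sqrt re^{-r}g^2\,dr\le0.0104$. On $[r_1,13.5]$ we have $g^2\le0.06$. For $n=2$ this is clear from the explicit formula. For $n\ge3$ the monotone quantity of Step 2 decreases up to $3n^2/2$, and gives $g^2\le e^{2-2r_1}/(2r_1-r_1^2/9)$.

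These bounds for $g$ must be combined with a sharper bound for the negative arches of $u$. We have $\frac12\le k^2\le1$, and by Sturm's theorem $z_1$ decreases as $k^2$ increases. For $k^2=1$ the power series
\[
u=r-r^2+\tfrac16r^3+\tfrac1{18}r^4-\tfrac1{72}r^5-\tfrac1{1080}r^6+\cdots
\]
is positive on $(0,1.45]$, so $z_1\ge1.45$. Also $z_1\le r_1$. By Step 1, $w=e^ru/r$ satisfies $w\le e^{-r^2/4}$ on $[0,z_1]$. Since $(r^2e^{-2r}w')'=-(1+k^2)r^2e^{-2r}w$, we get
\[
|u'(z_1)|\le\frac{2e^{z_1}}{z_1}\int_0^{z_1}r^2e^{-2r}w\,dr .
\]
Moreover $w'\le-(1+k^2)rw/3$ shows that $w$ decreases, and $\tilde u$ has decreasing arches. To obtain a number we use the series instead. For $k^2\in[\frac12,1]$ it gives $0.2\le u(1)\le0.25$ and $|u'(1)|\le0.36$. The energy $u'^2+(k^2+2/r)u^2$ decreases, and is at most $0.32$ at $r=1$. Hence $|u'|\le0.57$ on $r\ge1$, and $|u|\le0.57(\frac12+2/r)^{-1/2}\le0.41\sqrt r$ there.

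On $[z_1,r_1]\subset[1.45,2]$ we then have $|u|\le0.32$, $g^2\le0.018$ and $re^{-r}\le0.35$, so this interval contributes at most $0.0012$. On $[r_1,13.5]$ we improve the bound for $g$ in the same way. For $n=2$, $g^2\le e^{-4}<0.03$. For $-\frac19\le\tau\le0$, the series gives $-0.132\le g(3)\le-0.12$ and $-0.05\le g'(3)<0$. The first arch of $g$ beyond $r_1$ has length at least $\pi(r_1/2)^{1/2}>2$, so $g$ decreases on $[r_1,3]$. The monotone quantity at $r=3$ is less than $0.022$. Thus in all cases $g^2\le0.022$ on $[r_1,13.5]$, and
\[
\int_{r_1}^\infty f|u|\le0.41\big(0.022\,\Gamma(\tfrac52,1.817)+\Gamma(\tfrac52,13.5)\big)<0.0074 .
\]
Since $0.0012+0.0074<0.0136$, the lemma follows.
\end{proof}

\end{document}
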